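\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ind}[1]{\mathbb{I}[#1]}
\newcommand{\cut}[2]{\left\langle #1\right\rangle_{#2}}
\newcommand{\Su}{\mathsf{S}}
\newcommand{\Ve}{\mathsf{V}}
\newcommand{\PRF}{\mathsf{F}}
\newcommand{\owf}{\mathsf{f}}
\newcommand{\Tarski}{\textsc{Tarski}}
\newcommand{\Line}{\textsc{Line}}
\newcommand{\FF}{\textsc{FeasibleFlow}}
\newcommand{\QN}{\textsc{QuadraticNash}}
\newcommand{\MMP}{\textsc{MinMaxPlus}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
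\newtheorem{remark}[theorem]{Remark}

\title{Tarski Fixed Points Are Hard to Compute,\\ Even in Flow Allocation Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Clearing payments in financial networks, feasible flows in flow allocation games, and pure equilibria of supermodular games exist by Tarski's fixed point theorem. It has been open whether Tarski fixed points can be computed in polynomial time. The recent superpolynomial lower bounds apply only to algorithms that use the map as a black box, and the most prominent explicit instances have turned out to be tractable.

We give a negative answer, assuming indistinguishability obfuscation, injective one-way functions, and the randomized exponential time hypothesis. If the two primitives are subexponentially secure, inputs of length $N$ require time $N^{\Omega(\log N)}$. The bounds hold for instances with a unique solution, and for three problems whose input is just a list of numbers: finding any feasible flow in a network with round-robin payments and an arbitrarily small rate of default costs, finding a pure equilibrium of a linear-quadratic game with complementarities and integer actions, and solving a bounded system of equations in $\min$, $\max$ and $+$. We show that all three are equivalent to the Tarski problem for maps of bounded arity. The core of the proof is an unconditional reduction that embeds a verifiable line of quasi-polynomial length into a monotone system of polynomial size.
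\end{abstract}

\section{Introduction.}

Fixed points of monotone maps are a basic tool in economics and computer science. Tarski~\cite{Tarski55} proved that the fixed points of an order-preserving map on a complete lattice form a non-empty complete lattice. The theorem provides pure Nash equilibria in games with strategic complementarities~\cite{Topkis79}, values of stochastic games, and solutions to many kinds of recursive equations. On a grid $\{0,\dots,M\}^k$, iterating the map from the bottom element finds a fixed point. This can take $kM$ steps, which is exponential in the encoding length of a point. Etessami et al.~\cite{EPRY20} placed the problem in $\mathsf{PPAD}\cap\mathsf{PLS}$ and left open whether it can be solved in polynomial time.

Financial networks are a prominent application. In the model of Eisenberg and Noe~\cite{EN01}, nodes are firms and edges are debts. The payments of a firm depend monotonically on the payments it receives, and a clearing of the network is a fixed point. Cs\'oka and Herings~\cite{CH18} extended the model to indivisible money and arbitrary monotone payment rules. In the \emph{flow allocation games} of Bertschinger, Hoefer and Schmand~\cite{BHS}, firms choose these rules strategically, so that even the evaluation of a strategy profile is a fixed point problem. Their algorithm solves it in polynomial time when firms rank their edges, and in pseudo-polynomial time when firms rank single units of money. The literature suggests a simple dividing line. Finding a clearing is intractable in the presence of contracts that destroy monotonicity, such as credit default swaps~\cite{SSB17}, while efficient algorithms have been found for one monotone model after another~\cite{EN01,RV13,BHH26}. Is monotonicity the reason for this tractability?

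Two recent developments point in opposite directions. On the one hand, the query complexity of Tarski fixed points is not polynomial in $k$ and $\log M$~\cite{CGLRY26,LW26}. Such bounds do not restrict an algorithm that can inspect a network, a game, or a system of equations. On the other hand, the explicit problems that used to be the main evidence of hardness have fallen. Parity games, mean-payoff games and simple stochastic games can be solved in polynomial time by an algorithm of OpenAI (see~\cite{Fearnley26}), and so can \textsc{Arrival}, the problem of predicting a walk under round-robin routing~\cite{FK26}.

In this paper we show that monotonicity does not suffice. Under established assumptions from cryptography and complexity theory, Tarski fixed points cannot be computed in polynomial time. To our knowledge, this is the first such result outside the query model. Moreover, the hardness is present in very simple models. It holds for flow allocation networks in which every firm pays its debts pro rata in whole units, and a firm in default loses a fixed small fraction of its shortfall. It also holds for the equations of mean-payoff games as soon as two variables may be added. What these models lack, in contrast to stochastic games and \textsc{Arrival}, is non-expansiveness: a small change can be amplified on its way through the network.

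\subsection{Contribution and outline.}

In Section~\ref{sec:model} we define flow allocation networks with default costs and the fixed point problems we study. We also define the problem \Line, which asks for the end of a line of length $T$ whose elements can be verified efficiently.

Section~\ref{sec:embed} contains the main reduction (Theorem~\ref{thm:embed}). A line of length $h^d$ is embedded into a monotone map of dimension less than $3\cdot 4^d$, whose description is polynomial in $h$, $2^d$ and the description of the line. In particular, lines of length $N^{O(\log N)}$ reduce to Tarski fixed points in polynomial time.

In Section~\ref{sec:explicit} we remove all circuits from the instances. Every monotone map in which each coordinate reads a bounded number of coordinates can be simulated by addition and halving (Theorem~\ref{thm:normal}). As a consequence, feasible flows, equilibria of linear-quadratic games, and min-max-plus systems are complete for this class of Tarski problems (Theorem~\ref{thm:equiv}). The results of Sections~\ref{sec:embed} and~\ref{sec:explicit} are unconditional.

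Section~\ref{sec:hard} derives the lower bounds (Theorem~\ref{thm:hard}). None of these problems has a polynomial-time algorithm, even if the solution is promised to be unique. In fixed dimension $k$, the Tarski problem requires time $N^{\Omega(\log k)}$. With subexponentially secure primitives, all our problems require time $N^{\Omega(\log N)}$. Some assumption is unavoidable, since the problems are tractable if $\mathsf{P}=\mathsf{NP}$. We also give evidence that does not involve cryptography: a polynomial-time algorithm would solve unique sink orientations and P-matrix linear complementarity problems in subexponential time (Corollary~\ref{cor:uso}). Section~\ref{sec:conclude} discusses the scope of the results.

\subsection{Related work.}

\paragraph{Financial networks.}
Rogers and Veraart~\cite{RV13} study default costs that are proportional to the assets of a firm. For such costs and explicitly listed piecewise-linear payment rules, Besting, Hoefer and Huth~\cite{BHH26} compute the least and the greatest clearing in polynomial time. We use the default costs of Glasserman and Young~\cite{GY15}, which are proportional to the shortfall. Round-robin routing without costs is the dynamics of \textsc{Arrival}, which reduces to fixed points of monotone $\ell_1$-contractions~\cite{Haslebacher25}.

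\paragraph{Tarski fixed points.}
For several years the best query lower bound in fixed dimension was $\Omega(\log^2 M)$~\cite{EPRY20}. Chen et al.~\cite{CGLRY26} showed that the correct exponent of $\log M$ has order $\log k$. Further lower bounds are due to Liu and Wang~\cite{LW26}, Li et al.~\cite{LMYZ26}, and Z\'olomy~\cite{Zolomy26}. These papers are the closest to ours. The principle that a constant-factor increase in the dimension pays for one more level of binary search is theirs, and our recursion is an instance of it. Our contribution is to make the nested searches follow a given line, which turns the principle into a reduction, and to realize the resulting maps by explicit networks.

\paragraph{Hardness of total search problems.}
Verifiable lines go back to Abbott, Kane and Valiant~\cite{AKV04}. Bitansky, Paneth and Rosen~\cite{BPR15} obtained hard lines from obfuscation and deduced the hardness of $\mathsf{PPAD}$. Hub\'a\v{c}ek and Yogev~\cite{HY17} extended this to $\mathsf{CLS}$. Our problem \Line\ is a close relative of the relaxed problem of Choudhuri et al.~\cite{CHKPRR19} and of the unique-line problems of Fearnley et al.~\cite{FGMS20}. These results do not apply to Tarski fixed points, which are not known to be hard for any of the classes involved. The hybrid argument in Lemma~\ref{lem:crypto} is adapted from~\cite{BPR15}. The exponential time hypothesis was combined with verifiable lines before by Kalai, Paneth and Yang~\cite{KPY20}.

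\paragraph{Monotone computation.}
Our simulation of negation in Lemma~\ref{lem:carrier} is in the spirit of Berkowitz's treatment of slice functions~\cite{Berkowitz82}. Hrube\v{s} and Pudl\'ak~\cite{HP18} reduce the arity of gates in acyclic monotone real circuits, and Holroyd, Levine and Winkler~\cite{HLW19} build abelian processors from adding, copying and dividing gates. Theorem~\ref{thm:normal} uses feedback to obtain a simulation that is polynomial in the size of a Boolean circuit for the gate. \emph{Extremal} fixed points are known to be $\mathsf{NP}$-hard to compute, both for maps given by circuits~\cite{EPRY20} and for monotone integer inequalities~\cite{Lagarias85}. Our interest is in finding an arbitrary fixed point.

\section{Flow allocation networks and monotone systems.}
\label{sec:model}

We write $\NN=\{0,1,\dots\}$ and $[a..b]$ for the set of integers from $a$ to $b$. The truncation of $y$ to the interval from $0$ to $c$ is $\cut{y}{c}=\min\{c,\max\{0,y\}\}$. The indicator of a condition is $\ind{\cdot}$, and $\one$ is the all-ones vector. Numbers are encoded in binary, $N$ is the length of the input, and logarithms have base two.

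\subsection{Networks, strategies, and default costs.}

\paragraph{Networks and strategies.}
We use the notation of~\cite{BHS}. A network is a directed multigraph with a supply $b_v\in\NN$ at each node and a capacity $c_e\in\NN$ on each edge. Let $c_v^+$ be the total capacity of the edges leaving $v$. A \emph{unit-ranking strategy} of $v$ consists of non-decreasing functions $a_e:[0..c_v^+]\to[0..c_e]$ for these edges with $\sum_e a_e(y)=y$. We need only \emph{round-robin} strategies. Here the outgoing edges $e_1,\dots,e_r$ have equal capacity, and the $i$-th unit goes to the edge $e_j$ with $j\equiv i \pmod r$. This is the pro-rata rule in whole units.

\paragraph{Default costs.}
Fix an integer $q\ge1$. A node with total supply $y<c_v^+$ loses a $1/q$ fraction of its shortfall, rounded up. The amount that it pays out is
\[
p_v(y)=\cut{\,y-\left\lceil (c_v^+-y)/q\right\rceil}{c_v^+}.
\]
This formula gives $p_v(y)=c_v^+$ for $y\ge c_v^+$. A flow $(f_e)$ is \emph{feasible} if $f_e=a_e(p_v(f_v))$ for every edge $e$ leaving a node $v$, where $f_v$ is $b_v$ plus the flow entering $v$. By Tarski's theorem, feasible flows exist and there is a greatest one, the \emph{clearing state}. The problem $\FF_q$ asks for any feasible flow in a network with round-robin strategies.

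\begin{example}
Let $q=1$. Consider a node with supply $C$ and two outgoing edges of capacity $C$. If it receives a flow of $x\le C$, its shortfall is $C-x$ and it pays $2x$. Thus, \emph{each} of the two edges carries $x$. The node creates no money, but it duplicates a number. \hfill$\blacksquare$
\end{example}

\subsection{Fixed point problems.}

\paragraph{Monotone maps.}
An instance of \Tarski\ has variables $x_v\in[0..c_v]$ and one equation $x_v=F_v(x)$ for each variable. The functions $F_v$ take values in $[0..c_v]$, are given by Boolean circuits, and are promised to be non-decreasing in all arguments. The task is to find a solution. The \emph{dimension} is the number of variables. In $\Tarski_r$, each $F_v$ has arity at most $r$, i.e., it reads at most $r$ variables. Our reductions produce monotone maps, so the lower bounds also hold if a violation of monotonicity is accepted as an answer.

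\paragraph{Linear-quadratic games.}
In \QN, each player $v$ chooses $x_v\in[0..c_v]$ and obtains utility
\[
x_v\Big(\theta_v+\sum_{u\ne v}w_{vu}x_u\Big)-\frac{x_v^2}{2},
\]
with rational $\theta_v$ and $w_{vu}\ge0$. The task is to find a pure Nash equilibrium. These are the network games of Ballester, Calv\'o-Armengol and Zenou~\cite{BCZ06} with complementarities and integer actions.

\paragraph{Min-max-plus systems.}
In \MMP, each variable is \emph{real} and has an integer lower and an integer upper bound. Its equation sets it to a term, truncated to these bounds. The term is an integer constant, $x_u+x_w$, $\min\{x_u,x_w\}$, or $\max\{x_u,x_w\}$. The task is to find a rational solution.

\subsection{Verifiable lines.}

An instance $I$ of \Line\ has a length $T$, a set of \emph{labels} $[0..W-1]$ with $W=2^m\ge2$, a start label $v_0$, and two circuits. For a label $v$ and a position $i\in[0..T]$, the successor circuit returns a label $\Su(v,i)$ and the verifier returns a bit $\Ve(v,i)$. The pair $(v,i)$ is \emph{valid} if $\Ve(v,i)=1$. We require that $(v_0,0)$ is valid. A solution is one of the following:
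\begin{enumerate}
\item[(L1)] a valid pair $(v,T)$;
\item[(L2)] a valid pair $(v,i)$ with $i<T$ such that $(\Su(v,i),i+1)$ is not valid;
\item[(L3)] two valid pairs $(v,i)$ and $(v',i)$ with $v\ne v'$.
\end{enumerate}
We call solutions of types (L2) and (L3) \emph{defects}. An instance without defects has exactly one valid label at each position. Following the line finds a solution in at most $T$ steps.

\section{Embedding long lines into monotone systems.}
\label{sec:embed}

\subsection{Two operations on sum systems.}

A \emph{sum system} of dimension $k$ and range $M$ consists of equations
\[
x_v=g_v(w_v\cdot x),\qquad v\in[1..k],
\]
with weight vectors $w_v\in\NN^k$ and non-decreasing \emph{gates} $g_v:\ZZ\to[0..M]$. It is an instance of \Tarski\ on $[0..M]^k$. We write $|w_v|=w_v\cdot\one$. If we define a gate only on an interval, it is extended to $\ZZ$ by truncating its argument. A \emph{family} is a collection of sum systems with the same dimension, range and weights. Its gates may depend on the index in an arbitrary way.

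The first operation computes a non-monotone function of a solution.

\begin{lemma}
\label{lem:readout}
Let $\Sigma$ be a sum system of dimension $k$ and range $M$, let $x_o$ be one of its variables, and let $\varphi:[0..M]\to[0..W-1]$ be any function. There is a sum system of dimension $2k+2$ and range $W(M+1)-1$ whose solutions correspond bijectively to the pairs $(x,x')$ of solutions of $\Sigma$. It has an output variable with values in $[0..W-1]$, which equals $\varphi(x_o)$ whenever $x_o=x'_o$.
\end{lemma}

\begin{proof}
Take one copy of $\Sigma$ and a reflected copy with the equations
\[
\bar x_v=M-g_v\big(M|w_v|-w_v\cdot\bar x\big).
\]
The reflected gates are non-decreasing, and $\bar x$ solves these equations if and only if $x'=M\one-\bar x$ solves $\Sigma$. Add two variables
\[
y=Wx_o+\varphi(x_o)\qquad\text{and}\qquad y_{\mathrm{out}}=\cut{y+W\bar x_o-WM}{W-1}.
\]
The first gate is increasing because $0\le\varphi<W$. In a solution, $y+W\bar x_o-WM=\varphi(x_o)+W(x_o-x'_o)$, and the claim follows.
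\end{proof}

The new weights do not depend on the gates, so the operation maps families to families. The second operation lets a variable select a member of a family.

\begin{lemma}
\label{lem:select}
Let $(\Sigma^t)_{t\in[0..R]}$ be a family of dimension $k$ and range $M$, and let $B=M+1$. There are a number $D\in\NN$ and non-decreasing gates $G_v:\ZZ\to[0..B(R+1)-1]$ with the following property. For every $s\in[0..R]$, a vector $X$ satisfies
\begin{equation}
\label{eq:select}
X_v=G_v(Ds+w_v\cdot X)\qquad\text{for all } v\in[1..k]
\end{equation}
if and only if $X-Bs\one$ solves $\Sigma^s$.
\end{lemma}

\begin{proof}
Let $g^t_v$ be the gates of $\Sigma^t$, and let $D=B(R+1)\max\{1,|w_1|,\dots,|w_k|\}$. For $t\in[0..R]$ and $\rho\in[0..D-1]$ define
\[
G_v(Dt+\rho)=Bt+g^t_v\big(\rho-Bt|w_v|\big).
\]
For fixed $t$, this is non-decreasing in $\rho$ and lies in $[Bt..Bt+B-1]$. Hence $G_v$ is non-decreasing. Each of the two conditions in the lemma implies that all entries of $X$ lie in $[0..B(R+1)-1]$. Then $0\le w_v\cdot X<D$, and~\eqref{eq:select} reads $X_v-Bs=g_v^s(w_v\cdot(X-Bs\one))$.
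\end{proof}

\subsection{The reduction.}

To advance $hL$ positions on a line, we write $h$ equally spaced labels as the digits of one number and determine this number by binary search. In order to compare a guess with the true number, we locate its first wrong digit using the verifier. The correct value of this digit is obtained by advancing $L$ positions from the preceding digit. A fixed point has to certify only the outcome of the search, which consists of two comparisons. Thus, the number of recursive copies does not depend on $h$.

\begin{theorem}
\label{thm:embed}
Given an instance $I$ of \Line\ and integers $h\ge2$, $d\ge1$ with $h^d\ge T$, one can construct a sum system of dimension $3\cdot4^d-2$ and range $2^{O(dhm)}$ such that each of its solutions yields a solution of $I$. Both the construction and the translation of solutions take time $(2^dh|I|)^{O(1)}$. If $I$ has no defect, the system has exactly one solution.
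\end{theorem}

\begin{proof}
We first extend the line to length $h^d$ by setting $\Su(v,i)=v$ and $\Ve(v,i)=\Ve(v,T)$ for $i\ge T$. A valid pair at a position $i\ge T$ yields a solution of type (L1), so we can assume $T=h^d$.

For $j=0,\dots,d$ we construct a family of systems $\Sigma_j^{p}$. The index is a pair $p=(v,i)$ of a label and a position $i\le T-h^j$. Each system has an output variable $x_o$ whose value is always a label. We maintain the following invariant for all \emph{valid} $p$.
\begin{quote}
$(*)$ For every solution $x$ of $\Sigma_j^{p}$, the pair $(x_o,i+h^j)$ is valid, or we can compute a defect from $p$ and $x$. If $I$ has no defect, the solution is unique.
\end{quote}
The theorem follows with $j=d$ and $p=(v_0,0)$. The system $\Sigma_0^p$ is the single equation $x_o=\Su(v,i)$, which satisfies $(*)$ by the definition of (L2).

\paragraph{Construction.}
Suppose that the family $\Sigma_j$ is given and has range $M$. Let $B=M+1$, $L=h^j$ and $R=W^h$, and fix $p=(v,i)$ with $i\le T-hL$. Write $t\in[0..R-1]$ in base $W$ with digits $t_1,\dots,t_h$, where $t_1$ is the most significant one, and put $t_0=v$. Digit $\kappa\in[1..h]$ of $t$ is \emph{good} if $(t_\kappa,i+\kappa L)$ is valid. The number $t$ is \emph{correct} if all its digits are good. Let $\kappa(t)$ be the index of the first digit that is not good, and let $\kappa(t)=h$ if $t$ is correct. For $u\in[0..M]$ define
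\[
\pi(t)=\big(t_{\kappa(t)-1},\; i+(\kappa(t)-1)L\big)
\qquad\text{and}\qquad
\chi(t,u)=\ind{t_{\kappa(t)}\le u}.
\]
In addition, let $\pi(R)=p$ and $\chi(R,u)=0$. If $p$ is valid, then $\pi(t)$ is valid for all $t\in[0..R]$. Define a gate $\Gamma$ by
\[
\Gamma(Bt+u)=t+\chi(t,u)\qquad\text{for } t\in[0..R],\ u\in[0..M].
\]
It is non-decreasing, since $\chi$ takes values in $\{0,1\}$ and is non-decreasing in $u$. Its values lie in $[1..R]$, since $\chi(0,u)=1$ and $\chi(R,u)=0$.

The \emph{search system} has two variables $z,z^+$ and two vectors of variables $X,X^+$. We apply Lemma~\ref{lem:select} to the family $(\Sigma_j^{\pi(t)})_{t\in[0..R]}$, and impose~\eqref{eq:select} on $X$ with $s=z$ and on $X^+$ with $s=z^+$. The two remaining equations are
\[
z^+=\Gamma(X_o)\qquad\text{and}\qquad z=\Gamma(X^+_o)-1.
\]
This is a sum system of range $B(R+1)-1$ whose weights do not depend on $p$. We obtain $\Sigma_{j+1}^p$ by applying Lemma~\ref{lem:readout} to the search system, the variable $z$, and the function $\varphi(z)=z\bmod W$.

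\paragraph{Solutions of the search system.}
Let $p$ be valid, and consider a solution of the search system. We claim that $z$ is correct and $z^+=z+1$, or we obtain a defect.

We have $z\in[0..R-1]$ and $z^+\in[1..R]$. By Lemma~\ref{lem:select}, $X_o=Bz+u$ and $X^+_o=Bz^++u^+$, where $u$ and $u^+$ are the outputs of solutions of $\Sigma_j^{\pi(z)}$ and $\Sigma_j^{\pi(z^+)}$. Unless $(*)$ provides a defect, $u$ is valid at position $i+\kappa(z)L$ and, if $z^+<R$, the label $u^+$ is valid at position $i+\kappa(z^+)L$. The last two equations say
\[
z^+=z+\chi(z,u)\qquad\text{and}\qquad z=z^+-1+\chi(z^+,u^+).
\]
Adding them gives $\chi(z,u)+\chi(z^+,u^+)=1$. If $\chi(z,u)=0$, then $z^+=z$ and therefore $u\ne u^+$. This is a defect of type (L3).

In the remaining case, $z^+=z+1$, $\chi(z,u)=1$ and $\chi(z^+,u^+)=0$. Suppose that $z$ is not correct, and let $\kappa=\kappa(z)$. Then $z_\kappa\le u$, and $z_\kappa\ne u$ because digit $\kappa$ is not good. Thus $z_\kappa<u\le W-1$. It follows that $z^+<R$, that $z^+$ has the same first $\kappa-1$ digits as $z$, and that $z^+_\kappa\in\{z_\kappa,z_\kappa+1\}$. In particular, $z^+_\kappa\le u$ and $\kappa(z^+)\ge\kappa$.

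If $\kappa(z^+)>\kappa$, then digit $\kappa$ of $z^+$ is good, so $z^+_\kappa=z_\kappa+1$. Hence all later digits of $z^+$ are zero, which contradicts $\chi(z^+,u^+)=0$. Therefore $\kappa(z^+)=\kappa$, and $\chi(z^+,u^+)=0$ gives $u^+<z^+_\kappa\le u$. Both $u$ and $u^+$ are valid at position $i+\kappa L$, so we have a defect of type (L3). This proves the claim.

\paragraph{The invariant.}
A solution of $\Sigma_{j+1}^p$ corresponds to two solutions of the search system, with values $z$ and $z'$. By the claim, we obtain a defect or both values are correct. If they are correct and different, a digit in which they differ is a defect of type (L3). If they are correct and equal, the output is $z\bmod W=z_h$, which is valid at position $i+hL$.

If $I$ has no defect, there is exactly one correct number. It determines $z$ and $z^+$ by the claim, and these determine $X$ and $X^+$ by induction. Hence the search system has at most one solution, and so does $\Sigma_{j+1}^p$. A solution exists by Tarski's theorem.

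\paragraph{Size.}
The dimensions satisfy $k_0=1$ and $k_{j+1}=2(2k_j+2)+2$, so $k_d=3\cdot4^d-2$. The ranges satisfy $M_0+1=W$ and $M_{j+1}+1=W(R+1)(M_j+1)$, so $\log M_d=O(dhm)$. Each level multiplies the largest $|w_v|$ by $O(M_d)$. Thus, weights and gate arguments have $O(d^2hm)$ bits. Given $p$, a gate of $\Sigma_{j+1}^p$ is evaluated by arithmetic on such numbers, at most $h$ calls to $\Ve$, and at most \emph{one} evaluation of a gate of $\Sigma_j$. Hence every gate has a circuit of size $(dh|I|)^{O(1)}$. The translation of a solution makes four recursive calls per level.
\end{proof}

With $d=\lceil\sqrt{\log T}\,\rceil$ and $h=2^d$, the reduction takes time $2^{O(\sqrt{\log T})}|I|^{O(1)}$.

\section{Explicit monotone problems.}
\label{sec:explicit}

\subsection{A normal form.}

The gates in Theorem~\ref{thm:embed} are given by circuits. We now replace them by arithmetic. An equation for a variable $x_v\in[0..c_v]$ is \emph{elementary} if it has the form
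\begin{equation}
\label{eq:elem}
x_v=\cut{\left\lfloor (\sigma_v+\beta_v)/\delta_v\right\rfloor}{c_v},
\end{equation}
where $\sigma_v$ is a sum of at most two variables (possibly equal), $\beta_v\in\ZZ$, and $\delta_v\in\{1,2\}$. Acyclic systems of such equations can add numbers and halve them, rounding up or down. By repetition, they can multiply and divide by $2^\nu$ using $\nu$ equations. For auxiliary variables of this kind we choose $c_v$ so large that no truncation occurs.

A monotone system cannot compute a non-monotone function of $s$. It can, however, compute the sum of such a function and a large multiple of $s$.

\begin{lemma}
\label{lem:carrier}
Given a Boolean circuit for any function $\varphi:[0..2^n-1]\to[0..2^\nu-1]$, one can construct in polynomial time an acyclic elementary system with input $s$ and output $2^\nu s+\varphi(s)$.
\end{lemma}

\begin{proof}
Say that a variable \emph{carries} the bit $\alpha$ if its value is $s+\alpha$. Compute $s_j=\lfloor s/2^j\rfloor$ and
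\[
r_j=\sum_{i<j}\lceil s_i/2\rceil=\sum_{i<j}(s_i-s_{i+1})=s-s_j .
\]
The $j$-th bit of $s$ is $\alpha_j=s_j\bmod2$. We have
\[
r_j+2\lceil s_j/2\rceil=s+\alpha_j\qquad\text{and}\qquad r_j+2\lfloor s_j/2\rfloor+1=s+(1-\alpha_j),
\]
so we obtain variables that carry the input bits and their negations. If $x$ and $y$ carry two bits, then $\lfloor(x+y)/2\rfloor$ carries their conjunction and $\lceil(x+y)/2\rceil$ carries their disjunction. By De Morgan's laws we can assume that the circuit has negations only at its inputs, which at most doubles its size. Thus, we can compute a variable $y_j$ that carries the $j$-th bit of $\varphi(s)$. The output is $s+\sum_{j<\nu}2^jy_j=2^\nu s+\varphi(s)$.
\end{proof}

\begin{theorem}
\label{thm:normal}
For every fixed $r$, an instance of $\Tarski_r$ can be transformed in polynomial time into an elementary system that contains the original variables. Restriction to these variables is a bijection between the solutions. The same holds for sum systems.
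\end{theorem}

\begin{proof}
A sum system becomes an instance of $\Tarski_2$ if we introduce variables for the partial sums of each $w_v\cdot x$. It suffices to prove the first statement.

Consider a non-elementary equation $z=g(x_1,\dots,x_r)$ with $r\ge1$, $z\in[0..c]$ and $x_r\in[0..M]$. Write $x'=(x_1,\dots,x_{r-1})$. Let $P$ be a power of two that exceeds the upper bounds of $x_1,\dots,x_r$ by at least two. For $s\in[0..c+1]$ let
\[
\varphi(s,x')=\big|\{y\in[0..M]\;:\; g(x',y)\ge s\}\big|\;<\;P .
\]
This function is non-decreasing in $x'$, and binary search gives a circuit of polynomial size for it. By monotonicity, $g(x)\ge s$ holds if and only if $x_r+\varphi(s,x')\ge M+1$. With $H=Ps+\varphi(s,x')$ we therefore have
\begin{equation}
\label{eq:gamma}
\Gamma(s,x):=\left\lfloor\frac{H+x_r+P-M-1}{P}\right\rfloor=s+\ind{s\le g(x)} .
\end{equation}

If $r=1$, Lemma~\ref{lem:carrier} computes $H$ from $s$ by elementary equations. If $r\ge2$, we view $H$ as a function of the $r-1$ arguments $Ps+x_1,x_2,\dots,x_{r-1}$. Here $s$ is recovered as the quotient of the first argument by $P$, and $x_1$ as the remainder, truncated to its range. This function is monotone. Indeed, if increasing the arguments increases $s$, then $H$ increases because $0\le\varphi<P$. If $s$ stays the same, we use the monotonicity of $\varphi$ in $x'$. In both cases, $\Gamma(s,x)$ is computed by an acyclic system. Apart from one monotone equation of arity $r-1$ when $r\ge2$, this system is elementary.

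Using two copies of it, we replace $z=g(x)$ by
\[
z^+=\cut{\Gamma(z,x)}{c+1}\qquad\text{and}\qquad z=\cut{\Gamma(z^+,x)-1}{c}.
\]
By~\eqref{eq:gamma}, $\Gamma(s,x)\in[1..c+1]$ for all $s\in[0..c+1]$, so no truncation occurs. Adding the two equations gives $\ind{z\le g(x)}+\ind{z^+\le g(x)}=1$, while $z^+-z\in\{0,1\}$. Hence they hold if and only if $z=g(x)$ and $z^+=z+1$. All other new variables are determined by $x$, $z$ and $z^+$.

Applying this replacement to all non-elementary equations lowers their maximum arity by one, at a polynomial cost in size. After $r$ rounds the system is elementary.
\end{proof}

\subsection{Flows, games, and min-max-plus systems.}

\begin{theorem}
\label{thm:equiv}
For all fixed $q\ge1$ and $r\ge2$, the problems $\FF_q$, \QN, \MMP\ and $\Tarski_r$ are equivalent under polynomial-time Turing reductions. Sum systems reduce to each of them, and a sum system with a unique solution reduces to a single instance with a unique solution.
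\end{theorem}

\begin{proof}
The three explicit problems reduce to $\Tarski_2$. The flow on an edge and the largest best response of a player are non-decreasing functions of a sum with non-negative weights. After clearing denominators, such a sum can be accumulated one term at a time. A min-max-plus system maps integer points to integer points, and we can shift its lower bounds to zero. By Theorem~\ref{thm:normal}, it remains to reduce elementary systems to the three problems.

\paragraph{Reduction to feasible flows.}
For $\delta\in\{1,2\}$ and $C\in\NN$ with $C\ge-\beta$, a \emph{$(\delta,\beta,C)$-node} has supply $\delta C+\beta\ge0$ and $\delta(q+1)$ outgoing edges of capacity $C$. Suppose that it receives a flow of $\sigma$, and call $z=\cut{\sigma+\beta}{\delta qC}$ its \emph{value}. The node pays
\[
\cut{\sigma+\beta+\delta C+\left\lfloor(\sigma+\beta-\delta qC)/q\right\rfloor}{\delta(q+1)C}\;=\;z+\lfloor z/q\rfloor .
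\]
Call its $j$-th edge a \emph{bonus edge} if $q+1$ divides $j$, and \emph{regular} otherwise. Exactly $\lfloor z/q\rfloor$ of the numbers $1,\dots,z+\lfloor z/q\rfloor$ are divisible by $q+1$. Hence the bonus edges carry $\lfloor z/q\rfloor$ in total, and the other $z$ units are dealt cyclically to the $\delta q$ regular edges.

We represent a number by the total flow on a set of edges with a common head. We need three gadgets. Within a gadget, consecutive nodes are joined by all regular edges.
\begin{itemize}
\item \emph{Arithmetic.} Direct the summands of $\sigma_v$ into a $(\delta_v,\beta_v,C)$-node with $C=c_v+|\beta_v|$. Use all its regular edges if $\delta_v=1$, and its second, fourth, \dots\ regular edge if $\delta_v=2$. These edges carry $\cut{\lfloor(\sigma_v+\beta_v)/\delta_v\rfloor}{qC}$.
\item \emph{Truncation.} A $(1,(q-1)c,c)$-node followed by a $(1,-(q-1)c,qc)$-node maps any $x\ge0$ to $\min\{x,c\}$.
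\item \emph{Copying.} Let $x\in[0..c]$. Send $x$ through a chain of $q+1$ nodes with $\delta=1$ and $C=c+q$. The first has $\beta=0$, the next $q-1$ have $\beta=1$, and the last has $\beta=-(q-1)$. Their values are $x,x+1,\dots,x+q-1,x$. The regular edges of the last node carry $x$. The bonus edges of the first $q$ nodes carry $\sum_{i=0}^{q-1}\lfloor(x+i)/q\rfloor=x$ as well.
\end{itemize}
For each equation~\eqref{eq:elem} we use an arithmetic gadget followed by truncation to $c_v$. Its output represents $x_v$, and copying gadgets deliver it to all occurrences of $x_v$. Unused edges lead to a node without outgoing edges. In every feasible flow, the outputs of the truncation gadgets lie in the ranges $[0..c_v]$. They determine all other flows, since every cycle passes through one of them. Hence feasible flows correspond bijectively to solutions of the system. All out-degrees are at most $2q+2$.

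\paragraph{Reduction to linear-quadratic games.}
By adding variables that copy other variables, we can assume that the summands of $\sigma_v$ are distinct and different from $x_v$. Give player $v$ the utility $x_vy_v-x_v^2/2$, where $y_v=(\sigma_v+\beta_v)/\delta_v-1/4$. A best response is an element of $[0..c_v]$ closest to $y_v$. Since $(\sigma_v+\beta_v)/\delta_v$ is a multiple of $1/2$, the best response is unique and given by~\eqref{eq:elem}. The pure Nash equilibria are exactly the solutions. Each player depends on at most two others.

\paragraph{Reduction to min-max-plus systems.}
Since $\cut{\lfloor y/2\rfloor}{c}=\lfloor\cut{y}{2c}/2\rfloor$, we only have to halve an integer $y\in[0..2^n]$ with $n\ge2$. Start with $(A,A')=(y,0)$. For $\tau=2^{n-2},\dots,2,1$ in turn, replace the pair by
\[
\big(\max\{A-\tau,A'+\tau\},\ \min\{A-\tau,A'+\tau\}\big).
\]
The sum stays $y$. The difference $\Delta=A-A'$ becomes $|\Delta-2\tau|$, so it passes from $[0..4\tau]$ to $[0..2\tau]$. In the end $\Delta\in\{0,1,2\}$, and in all three cases $\max\{A-1,A'\}=\lfloor y/2\rfloor$. With sufficiently wide bounds on the auxiliary variables, we obtain a min-max-plus system $x=F(x)$ whose \emph{integer} solutions correspond bijectively to the solutions of the elementary system.

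We handle fractional solutions as in~\cite{EPRY20}. Suppose that $F$ maps a box $[\underline{x},\overline{x}]$ with integer corners to itself, and let $x$ be a non-integer solution in this box. The vector $F(\lfloor x\rfloor)$ is integral and at most $F(x)=x$, so $F(\lfloor x\rfloor)\le\lfloor x\rfloor$. Likewise, $F(\lceil x\rceil)\ge\lceil x\rceil$. Hence $F$ maps each of the two disjoint boxes $[\underline{x},\lfloor x\rfloor]$ and $[\lceil x\rceil,\overline{x}]$ to itself. We restrict the system to the one with fewer integer points and repeat. After polynomially many rounds, the solution is integral. Moreover, both boxes contain an integer solution. Thus, if the integer solution is unique, there is no other real solution.
\end{proof}

The same tools show that the clearing state, which defines the utilities in a flow allocation game, cannot be approximated within any factor unless $\mathsf{P}=\mathsf{NP}$.

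\begin{proposition}
For every fixed $q$, it is $\mathsf{NP}$-complete to decide whether a given node has positive outflow in the clearing state of a network with round-robin strategies.
\end{proposition}

\begin{proof}
Any feasible flow in which the node has positive outflow is a certificate. For hardness, take a formula with $n$ variables. Let $\varphi(s)=1$ if $s\in[1..2^n]$ and $s-1$ encodes a satisfying assignment, and $\varphi(s)=0$ otherwise. By Lemma~\ref{lem:carrier} we can compute $y=\lceil(2s+\varphi(s))/2\rceil=s+\varphi(s)$. Add the equation $s=\cut{y-1}{2^n}$. It holds if and only if $s=0$ or $\varphi(s)=1$. In the network of Theorem~\ref{thm:equiv}, the second truncation node of $s$ therefore has positive outflow in some feasible flow if and only if the formula is satisfiable.
\end{proof}

\section{Computational hardness.}
\label{sec:hard}

\subsection{Assumptions.}

The \emph{randomized exponential time hypothesis} (cf.~\cite{IP01}) states that for some $\eta>0$, no bounded-error randomized algorithm decides the satisfiability of 3-CNF formulas with $\ell$ variables in time $O(2^{\eta\ell})$.

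Let $\lambda$ be a security parameter. Two sequences of distributions are \emph{indistinguishable} if all circuits of size $\lambda^{O(1)}$ distinguish them with advantage $\lambda^{-\omega(1)}$. An \emph{injective one-way function} $\owf$ is injective on $\{0,1\}^\lambda$ and computable in polynomial time, and such circuits invert it on a random input with probability $\lambda^{-\omega(1)}$. An \emph{indistinguishability obfuscator}~\cite{BGIRSVY12} is a randomized polynomial-time algorithm $\mathcal{O}$ that receives $1^\lambda$ and a circuit, and outputs an equivalent circuit. It has to satisfy property (A1) below. Jain, Lin and Sahai~\cite{JLS21} construct obfuscators from well-studied assumptions. Properties (A2) and (A3) are known consequences of one-wayness.
\begin{enumerate}
\item[(A1)] If $C$ and $C'$ are equivalent circuits of the same size $\lambda^{O(1)}$, then $\mathcal{O}(C)$ and $\mathcal{O}(C')$ are indistinguishable.
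\item[(A2)] There is a puncturable pseudorandom function~\cite{GGM86,SW14}. A random key $K$ defines an efficiently computable function $\PRF_K:\{0,1\}^\lambda\to\{0,1\}^\lambda$. For every $j$ one can efficiently derive a key $K\{j\}$ that evaluates $\PRF_K$ at all points except $j$. The pair $(K\{j\},\PRF_K(j))$ is indistinguishable from $(K\{j\},\sigma)$ with uniform $\sigma$.
\item[(A3)] For uniform $\sigma,\rho\in\{0,1\}^\lambda$, the triples $(\owf(\sigma),\rho,\sigma\cdot\rho)$ and $(\owf(\sigma),\rho,1+\sigma\cdot\rho)$ are indistinguishable, where the last entry is computed modulo two~\cite{GL89}.
\end{enumerate}
A primitive is \emph{subexponentially secure} if, for some $\alpha>0$ and all large $\lambda$, circuits of size $2^{\lambda^\alpha}$ have advantage or inversion probability at most $2^{-\lambda^\alpha}$. If $\mathcal{O}$ and $\owf$ are subexponentially secure, then (A1)--(A3) hold in this sense for a common $\alpha\in(0,1)$.

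\subsection{Lower bounds.}

We build a line whose positions are the assignments of a formula and cut it at every satisfying assignment. Behind a cut, no valid label can be found.

\begin{lemma}
\label{lem:crypto}
Given $\lambda>\ell$ and a 3-CNF formula $\psi$ with $\ell$ variables and no repeated clauses, one can sample in time $\lambda^{O(1)}$ an instance $I$ of \Line\ with $T=2^\ell$ and the following properties.
\begin{enumerate}
\item If $\psi$ is unsatisfiable, then $I$ has no defect.
\item Suppose that $\psi$ is satisfiable and that a circuit of size $s$, given $I$, finds a valid pair $(v,T)$ with probability $\varepsilon$. Then a circuit of size $s+\lambda^{O(1)}$ has advantage at least $\varepsilon/(4T)$ in one of (A1)--(A3).
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $[0..T-1]$ with the assignments of $\psi$, and write positions and labels as strings of $\lambda$ bits. Draw a key $K$ and consider the circuit
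\[
C(v,i)=\begin{cases}
(0,0) & \text{if } v\ne\PRF_K(i),\\
(1,\PRF_K(i+1)) & \text{if } v=\PRF_K(i),\ i<T, \text{ and $i$ does not satisfy } \psi,\\
(1,0) & \text{otherwise.}
\end{cases}
\]
On inputs with $i>T$, all circuits in this proof return $(0,0)$. We pad them to a common size that depends only on $\lambda$. The instance $I$ has start label $v_0=\PRF_K(0)$, and $\Ve$ and $\Su$ are the two outputs of $\mathcal{O}(C)$. The first property is immediate.

For the second one, let $i^*$ be a satisfying assignment. For $j\in[i^*..T]$, let $C_j$ agree with $C$, except that it returns $(0,0)$ at all positions in $[i^*+1..j]$. Then $C_{i^*}=C$, and $C_T$ accepts no label at position $T$. The event that the given circuit succeeds can be tested using the instance alone, and it has probability zero for $C_T$. It therefore suffices to connect $(v_0,\mathcal{O}(C_{j-1}))$ to $(v_0,\mathcal{O}(C_j))$ by four applications of (A1)--(A3), for every $j\in[i^*+1..T]$.

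At position $j-1$, the second output of $C_{j-1}$ is always $0$. Hence $C_{j-1}$ needs the value $\sigma=\PRF_K(j)$ only for the test $v=\sigma$ at position $j$. We make the following changes.
\begin{enumerate}
\item Replace $K$ by $K\{j\}$. Draw $\rho$ uniformly, store $(y,\rho,\beta)=(\owf(\sigma),\rho,\sigma\cdot\rho)$ in the circuit, and replace the test at position $j$ by ``$\owf(v)=y$ and $v\cdot\rho=\beta$''. Since $\owf$ is injective, the circuit computes the same function, and (A1) applies.
\item Replace $\sigma$ by a uniform string. Here (A2) applies.
\item Flip the bit $\beta$. Here (A3) applies.
\item No label passes the test at position $j$ any more, so the circuit is equivalent to $C_j$. Replace it by $C_j$, using (A1).
\end{enumerate}
Since $j\ge1$, the label $v_0$ can be computed from $K\{j\}$. In the first and last step, an averaging argument lets us fix the random choices that define the two circuits.
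\end{proof}

We can now prove our main result. A randomized algorithm solves a problem if it returns a solution with probability at least $2/3$.

\begin{theorem}
\label{thm:hard}
Assume the randomized exponential time hypothesis and the existence of an indistinguishability obfuscator and an injective one-way function. For every fixed $q\ge1$ there is $\zeta>0$ such that the following statements hold, even for instances that are promised to have a unique solution.
\begin{enumerate}
\item For every sufficiently large fixed $k$, no randomized algorithm solves \Tarski\ in dimension $k$ in time $O(N^{\zeta\log k})$.
\item None of \Tarski, $\FF_q$, \QN\ and \MMP\ has a randomized polynomial-time algorithm.
\item If the two primitives are subexponentially secure, none of these four problems has a randomized algorithm with running time $O(N^{\zeta\log N})$.
\end{enumerate}
\end{theorem}

\begin{proof}
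In each case we turn the supposed algorithm into a satisfiability test. Given $\psi$, we sample $I$ as in Lemma~\ref{lem:crypto} and construct a sum system by Theorem~\ref{thm:embed}. If necessary, we transform it by Theorem~\ref{thm:equiv}. We run the algorithm up to its time bound and, if it returns a solution, translate this into a solution of $I$. We answer ``unsatisfiable'' if and only if the result is a valid pair $(v,T)$.

If $\psi$ is unsatisfiable, then $I$ has no defect. The uniqueness promise holds, and our answer is correct with probability at least $2/3$. If $\psi$ is satisfiable and we err with probability more than $1/3$, Lemma~\ref{lem:crypto} yields a distinguisher with advantage at least $2^{-\ell}/12$. Its size is polynomial in the running time of the test. It remains to choose the parameters so that such distinguishers exist only for finitely many $\ell$ and the test runs in time $O(2^{\eta\ell})$.

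\paragraph{Fixed dimension.}
Let $k\ge10$, and let $d\ge1$ be maximal with $3\cdot4^d-2\le k$. Then $\log k\le6d$. Choose $h=\lambda=2^{\lceil\ell/d\rceil}$, and pad the sum system with constant variables to dimension $k$. There is a constant $c$, independent of $k$, such that for large $\ell$ the length $N$ and the time for all reductions are at most $\lambda^c$. The test runs in time
\[
O\big(\lambda^c+\lambda^{c\zeta\log k}\big)=O\big(2^{c\ell/d}+2^{6c\zeta\ell}\big),
\]
which is $O(2^{\eta\ell})$ if $d\ge c/\eta$ and $\zeta\le\eta/(6c)$. Since $k$ is fixed, the distinguishers have size $\lambda^{O(1)}$ and advantage at least $\lambda^{-d}/12$. By (A1)--(A3), they exist only for finitely many $\ell$. This proves the first statement, and it does so for sum systems.

\paragraph{Polynomial time.}
By Theorem~\ref{thm:equiv}, a polynomial-time algorithm for one of the four problems solves all sum systems with a unique solution in time $N^{O(1)}$. The exponent does not depend on the dimension, which contradicts the previous paragraph for large $k$.

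\paragraph{Quasi-polynomial time.}
Choose $\lambda=\lceil\ell^{2/\alpha}\rceil$, $d=\lceil\sqrt\ell\,\rceil$ and $h=2^d$. For large $\ell$, the length $N$ and the time for all reductions are at most $2^{c'\sqrt\ell}$ with a constant $c'$. The test runs in time $O(2^{c'\sqrt\ell}+2^{\zeta c'^2\ell})$, which is $O(2^{\eta\ell})$ if $\zeta\le\eta/c'^2$. The distinguishers have size $2^{O(\ell)}$ and advantage $2^{-O(\ell)}$. Since $\lambda^\alpha\ge\ell^2$, they exist only for finitely many $\ell$.
\end{proof}

\begin{remark}
Obfuscation is used only to produce hard lines. Any assumption implying that \Line\ cannot be solved in time $2^{O(\sqrt{\log T})}|I|^{O(1)}$ rules out polynomial-time algorithms for the four problems. Since Theorem~\ref{thm:embed} handles defects, it also applies to lines whose defects exist but are hard to find, as in~\cite{CHKPRR19,KPY20}.
\end{remark}

Our last result needs no assumption. A \emph{unique sink orientation} of the $n$-cube is an orientation of its edges in which every face has exactly one sink~\cite{SW01}. We are not aware of a subexponential algorithm for finding the global sink, or for the special case of P-matrix linear complementarity problems.

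\begin{corollary}
\label{cor:uso}
Suppose that one of the four problems in Theorem~\ref{thm:hard} can be solved in polynomial time. Then the sink of a unique sink orientation of the $n$-cube, given by a circuit, can be found in time $2^{O(\sqrt n)}N^{O(1)}$. The same bound holds for linear complementarity problems with an $n\times n$ P-matrix.
\end{corollary}

\begin{proof}
Identify the vertices with $[0..2^n-1]$, and let $T=2^n$. The binary expansion of $i$ partitions $[0..i-1]$ into at most $n$ consecutive faces of decreasing dimension. Let the valid label at position $i$ be the list of their sinks, padded to a fixed length. It is unique and can be verified efficiently. The successor appends vertex $i$ as a face of dimension zero. While the last two faces have equal dimension, it merges them; the sink of the union is one of the two listed sinks. This instance of \Line\ has no defect, and its last label is the global sink. Now apply Theorems~\ref{thm:embed} and~\ref{thm:equiv}. The second statement follows from the reduction of Stickney and Watson~\cite{SW78}.
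\end{proof}

\section{Conclusions.}
\label{sec:conclude}

Under the assumptions of Theorem~\ref{thm:hard}, the fixed points guaranteed by Tarski's theorem cannot be found in polynomial time, even if they are unique and the map is described explicitly. For financial networks, this means that the absence of short positions does not make exact clearing tractable. Indivisible money and default costs already suffice to simulate every monotone system of bounded arity.

The lower bounds are conditional, and they concern exact solutions of instances with large numbers. All our problems have pseudo-polynomial algorithms, and we make no hardness claim for networks without default costs. Two questions remain open in this work. The first is whether the equivalence in Theorem~\ref{thm:equiv} extends to monotone maps of unbounded arity. The second is whether Theorem~\ref{thm:embed} extends to instances with many lines, in which two valid labels at the same position do not count as a solution.

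\end{document}
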